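\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{examp}[thm]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\dd}{\mathsf d}
\newcommand{\sA}{\mathsf A}
\newcommand{\sW}{\mathsf W}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\fh}{\mathfrak h}
\newcommand{\z}{\mathbf z}
\newcommand{\w}{\mathbf w}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title[Mean-field dynamics of non-abelian anyons]{On the derivation of the non-abelian Chern-Simons-Schr\"odinger system from the dynamics of ideal anyons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
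We derive the non-abelian Chern-Simons-Schr\"odinger system from the quantum dynamics of $N$ ideal non-abelian anyons. The particles are points in the plane, coupled only through a unitary representation of the braid group. For $SU(n)$ anyons at level $\ell$, with $N/\ell$ tending to any positive constant, we prove that condensation persists for all time. The condensate solves the system with gauge group $SU(n)$ and with a repulsive cubic term whose strength is fixed by the statistics. No regularity beyond bounded energy per particle is assumed. We also construct many-body initial data for every condensate of finite energy and variance. Previous derivations concern abelian anyons with smeared fluxes.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The non-abelian Chern-Simons-Schr\"odinger system}

For a field $u(t,z)\in\C^n$, where $z=(x,y)\in\R^2$, the non-abelian Chern-Simons-Schr\"odinger system reads
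\begin{equation}\label{CSS}
\begin{cases}
iD_tu=-(D_x^2+D_y^2)u+2g|u|^2u,\\
F_{xy}=L(uu^*),\quad F_{tx}=L(J_y),\quad F_{ty}=-L(J_x).
\end{cases}
\end{equation}
Here $D_\mu=\partial_\mu+iA_\mu$ with Hermitian $n\times n$ matrices $A_\mu$, the curvature is defined by $iF_{\mu\nu}=[D_\mu,D_\nu]$, and
\[
J_\mu=i\big(u(D_\mu u)^*-(D_\mu u)u^*\big),\qquad L(M)=a\Tr M+bM,
\]
with real constants $a,b$. Throughout the paper $g=a+b\ge0$. When $a=-b/n$ the curvature is traceless and the gauge group is $SU(n)$. The case $n=1$ is the model of Jackiw and Pi \cite{JP}. The non-abelian model goes back to \cite{Gr,DJPT}. Its formal quantization describes particles with non-abelian braid statistics \cite{BJP,LO}. Our aim is to go in the opposite direction and recover \eqref{CSS} from the particles.

We use the axial gauge, in which $A_x=0$ and the potentials vanish at $x=-\infty$. Put $\partial_x^{-1}=\int_{-\infty}^x$ and
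\[
\sA(f,f')=\partial_x^{-1}L(ff'^*),\qquad A:=A_y=\sA(u,u),\qquad A_0:=A_t=-\partial_x^{-1}L(J_y).
\]
Let $\dd=\partial_x+i\partial_y$, $\dd^*=-\partial_x+i\partial_y$, and
\[
v=(D_x+iD_y)u=\dd u-Au .
\]
We have $(\dd^*-A)v=-(D_x^2+D_y^2)u+g|u|^2u$ and $vu^*+uv^*=\partial_x(uu^*)-J_y$. Thus \eqref{CSS} becomes
\begin{equation}\label{ax}
i\partial_tu=\cH(u):=\dd^*v-\sA(u,u)v+\sA(v,u)u+\sA(u,v)u .
\end{equation}
The equation for $F_{ty}$ follows from \eqref{ax}; see \eqref{Fty}. The energy is
\[
E(u)=\|v\|_2^2=\|\partial_xu\|_2^2+\|D_yu\|_2^2+g\|u\|_4^4 .
\]
By \eqref{coer} below, the set $\cS_K=\{u\in H^1(\R^2;\C^n):\|u\|_2=1,\ E(u)\le K\}$ is bounded in $H^1$.

\subsection{Ideal anyons and the infinite hierarchy}

Let $\Omega_N\subset\R^{2N}$ be the set of $Z=(z_1,\dots,z_N)$ with distinct entries. A finite-dimensional unitary representation of the braid group $B_N$ defines a flat Hermitian bundle over $\Omega_N/S_N$, which we pull back to $\Omega_N$. We write $\sigma_1,\dots,\sigma_{N-1}$ for the images of the generators, and let them be the parallel transports along clockwise exchanges. Derivatives of sections are always covariant.

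A wave function is an $L^2$ section that is symmetric in $z_1,\dots,z_N$. The Hamiltonian $H$ of the ideal anyon gas is the Friedrichs extension of $-\Delta$ from $C_c^\infty(\Omega_N)$; see \cite{LQ}. We make two assumptions on the sequence of representations as $N\to\infty$.
\begin{itemize}
\item[(H1)] $(\sigma_j-e^{i\pi\alpha})(\sigma_j+e^{-i\pi\alpha'})=0$, where $\alpha,\alpha'\in[0,1)$, $2\pi N\alpha\to b+a$ and $2\pi N\alpha'\to b-a$.
\item[(H2)] $\|\sum_{\tau\in S_{n+1}}\operatorname{sgn}(\tau)\sigma_\tau\|\to0$, where $\sigma_\tau$ is the product of generators along a reduced word for $\tau$.
\end{itemize}

\begin{examp}[$SU(n)$ anyons at level $\ell$]\label{ex}
Let $n\ge2$, $\theta=\pi/(\ell+n)$, $q=e^{i\theta}$ and $[d]=\sin(d\theta)/\sin\theta$. The weight $\lambda\in\mathbb N^n$ of a word in the colors $1,\dots,n$ counts the occurrences of each color. A word is admissible if the weight of every initial segment satisfies $\lambda_1\ge\dots\ge\lambda_n\ge\lambda_1-\ell$. The Jones-Wenzl representation \cite{We} acts on the span of the admissible words in $(\C^n)^{\otimes N}$ by $\sigma_j=e^{-i\theta/n}T_j$. The operator $T_j$ acts on the letters in positions $j,j+1$ by
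\begin{equation}\label{wenzl}
T_j\,e_c\otimes e_c=q\,e_c\otimes e_c,\qquad
T_j\,e_c\otimes e_{c'}=\frac{q^d}{[d]}\,e_c\otimes e_{c'}+\sqrt{1-[d]^{-2}}\;e_{c'}\otimes e_c\quad(c\ne c'),
\end{equation}
where $d=\lambda_{c'}-\lambda_c+c-c'$ and $\lambda$ is the weight of the first $j-1$ letters. The eigenvalues of $T_j$ are $q$ and $-q^{-1}$. Only Young diagrams with at most $n$ rows occur, so the $q$-antisymmetrizer on $n+1$ strands vanishes. If $N/\ell\to\beta\in(0,\infty)$, then (H1) and (H2) hold with
\[
b=2\pi\beta,\qquad a=-2\pi\beta/n,\qquad g=2\pi\beta(1-1/n).
\]
\end{examp}

The Hilbert space is not a tensor power, so marginal densities must be defined by parallel transport. Write $Z=(\z,\w)$, where $\z=(z_1,\dots,z_k)$ are the \emph{tagged} particles, and take $R>\max|z_j|$. For $i=1,\dots,k$ in turn, \emph{park} particle $i$: slide it horizontally to the line $x=-R-1/i$, and then vertically to the $x$-axis. For almost every $Z$ there is no collision. Let $U(Z)$ be the parallel transport along this path, and put
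\[
\Phi^\flat(\z,\w)=U(Z)\Phi(Z).
\]
We identify different values of $R$ by sliding the parked particles along the axis. Then $\Phi^\flat$ takes values in a fiber that depends only on $\w$. We call $U$ the \emph{frame of order $k$}. The marginals of a normalized wave function $\Psi$ are the density matrices on $L^2(\R^{2k})$ with kernels
\[
\gamma_\Psi^{(k)}(\z;\z')=\int\ip{\Psi^\flat(\z',\w)}{\Psi^\flat(\z,\w)}\,d\w .
\]
Inner products are linear in the second slot. The diagonal of $\gamma^{(k)}_\Psi$ is the usual joint density of $k$ positions. Parking particle $k+1$ is a unitary map that does not involve $\z$, so $\gamma^{(k)}_\Psi=\Tr_{k+1}\gamma^{(k+1)}_\Psi$.

The corresponding object for a field $u$ is $\gamma_u(z;z')=u(z')^*u(z)$. It has rank at most $n$ and determines $u$ up to a constant matrix in $U(n)$, which is the freedom left by the axial gauge.

A \emph{test operator} is an operator on $L^2(\R^{2k})$ with kernel in $C_c^\infty$. It acts on $u^{\otimes k}$ through the space variables only. Let $u^{\otimes k}[i:f]$ be the tensor power with its $i$th factor replaced by $f$. A \emph{solution of the infinite hierarchy with energy at most $K$} is a family $\gamma^{(k)}(t)=\int\gamma_u^{\otimes k}d\mu_t(u)$, with $\mu_t$ a $U(n)$-invariant Borel probability measure on $\cS_K$, such that
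\begin{equation}\label{hier}
\frac d{dt}\Tr Q\gamma^{(k)}(t)=2\Im\sum_{i=1}^k\int\ip{u^{\otimes k}}{Q\,u^{\otimes k}[i:\cH(u)]}\,d\mu_t(u)
\end{equation}
holds in integrated form for all $k$ and all self-adjoint test operators $Q$.

\subsection{Main results}

\begin{thm}[Derivation of the system]\label{main}
Assume \textup{(H1)} and \textup{(H2)}. Let $u_0\in H^1(\R^2;\C^n)$ with $\|u_0\|_2=1$. Let $\Psi_N$ be normalized wave functions such that $\gamma^{(k)}_{\Psi_N}\to\gamma_{u_0}^{\otimes k}$ in trace norm for every $k$. Suppose that $\ip{\Psi_N}{H\Psi_N}\le CN$ or, more generally, that
\begin{equation}\label{tight}
\lim_{K\to\infty}\limsup_{N\to\infty}\|\mathbf 1(H>KN)\Psi_N\|=0 .
\end{equation}
Then, for all $t\in\R$ and $k\ge1$,
\[
\lim_{N\to\infty}\Tr\big|\gamma^{(k)}_{e^{-itH}\Psi_N}-\gamma_{u(t)}^{\otimes k}\big|=0,
\]
where $u$ is the solution of \eqref{ax} with $u(0)=u_0$.
\end{thm}

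The next theorem supplies the solution $u$. The one after it supplies the initial data.

\begin{thm}[Unconditional uniqueness in the energy class]\label{uniq}
\textup{(i)} For each $u_0\in H^1$, equation \eqref{ax} has exactly one solution in $L^\infty_{\rm loc}(\R;H^1)$ with $u(0)=u_0$, and uniqueness holds on every time interval containing $0$. Mass and energy are conserved. On bounded subsets of $H^1$ the map $u_0\mapsto u(t)$ is continuous for the $L^2$ norm.

\textup{(ii)} For every solution of \eqref{hier} with energy at most $K$, the measure $\mu_t$ is the image of $\mu_0$ under this flow.
\end{thm}

\begin{thm}[Condensed initial data]\label{data}
Consider Example \ref{ex} with any $\beta\in(0,\infty)$. For every normalized $u_0\in H^1(\R^2;\C^n)$ with $|z|u_0\in L^2$ there are normalized wave functions $\Psi_N$ such that $\ip{\Psi_N}{H\Psi_N}\le CN$ and $\gamma^{(k)}_{\Psi_N}\to\gamma_{u_0}^{\otimes k}$ in trace norm for every $k$.
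\end{thm}

To our knowledge, all earlier mean-field limits for anyons are abelian. For ground states with smeared fluxes, see Lundholm and Rougerie \cite{LR}, Girardot \cite{Gi} and Visconti \cite{Vi}. Ataei, Lundholm and Girardot \cite{ALG} proved an upper bound on the energy that includes point fluxes, and found there the quartic coupling $2\pi N\alpha$. The first dynamical result is due to Girardot and Lee \cite{GL}. It holds for small total flux, short times, and flux radius at least $(\log N)^{-1/2+\varepsilon}$. The closest work is that of Lee and Triay \cite{LT}, who treat flux radius $e^{-\kappa N}$ for all fluxes and times, with $H^4$ data and an explicit rate. For $n=1$, our constant $g$ is the limit of theirs as $\kappa\to\infty$. Both dynamical results use the description of abelian anyons as bosons with an explicit magnetic potential. For non-abelian anyons, Lundholm and Qvarfordt \cite{LQ} proved Hardy and Lieb-Thirring inequalities. Theorem \ref{main} gives no rate of convergence, and it does not apply at fixed level $\ell$.

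The proof follows the hierarchy method, with higher-order energy bounds used as in Erd\H os, Schlein and Yau \cite{ESY}. The quantum de Finetti theorem was brought to the uniqueness problem by T.~Chen, Hainzl, Pavlovi\'c and Seiringer \cite{CHPS}. X.~Chen and Smith \cite{CS} used it to express the self-generated potentials of a radial abelian Chern-Simons-Schr\"odinger hierarchy as multilinear forms in one-particle functions, and we treat our potentials in the same way. The passage from a hierarchy to individual trajectories is that of Ammari, Liard and Rouffort \cite{ALR}. For the abelian system in the Coulomb gauge, results corresponding to Theorem \ref{uniq}(i) are due to Huh \cite{Hu} and Lim \cite{Li}. Like Huh, we close the uniqueness argument with a logarithmic estimate of Yudovich type.

Two points are specific to the present problem. First, the gauge field arises from the jumps of the frame $U$, and the exchange of colors appears as an exchange of positions. Second, the singular pair correlations never have to be resolved. We factor $H=\sum_j\dd_j^*\dd_j$, as in the supersymmetric anyon model of \cite{GMFRS}, and prove that $\dd_j\Psi$ has one more derivative in $L^2$.

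\section{Proof of the Main Theorem}

\subsection{Setup}

Let $\fh_{N,K}$ be the space of wave functions in the range of $\mathbf 1(H\le KN)$, and put $h=H/N$. Implicit constants never depend on $N$. We use two known theorems.

\begin{thm}[Quantum de Finetti theorem \cite{St,HM}]\label{dF}
Let $\gamma^{(k)}$, $k\ge1$, be density matrices on $L^2(\R^2)^{\otimes k}$ that commute with permutations and satisfy $\gamma^{(k)}=\Tr_{k+1}\gamma^{(k+1)}$. Then $\gamma^{(k)}=\int\gamma^{\otimes k}d\nu(\gamma)$ for a unique Borel probability measure $\nu$ on the density matrices of $L^2(\R^2)$.
\end{thm}

\begin{thm}[Superposition principle {\cite[Theorem 7.1]{AT}}]\label{super}
Let $V$ be a Borel vector field on $\R^\infty$ each of whose components is bounded. Let $(\mu_t)_{t\in[0,T]}$ be a weakly continuous family of probability measures such that $\frac d{dt}\int P\,d\mu_t=\int dP[V]\,d\mu_t$ for all $C^1_b$ functions $P$ of finitely many coordinates. Then the $\mu_t$ are the time marginals of a probability measure concentrated on the integral curves of $V$.
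\end{thm}

\begin{lem}\label{bern}
Let $\nu$ be a finite measure on the density matrices and let $0\le F\le1$ be Borel. Then $F$ is a limit in $L^1(\nu)$ of functions $\Tr Q\gamma^{\otimes k}$, where $k\ge1$ and $0\le Q\le1$.
\end{lem}

\begin{proof}
Choose operators $0\le Q_m\le1$ such that the functions $p_m=\Tr Q_m\gamma$ generate the Borel sets. We may assume that $F$ is a continuous function of finitely many $p_m$. Approximate it by its Bernstein polynomials. In these, replace each factor $p_m$ or $1-p_m$ by a tensor factor $Q_m$ or $1-Q_m$. The resulting operators lie between $0$ and $1$.
\end{proof}

\subsection{Proof Assuming the Main Estimates}

We prove Theorem \ref{uniq}(i) in \S\ref{sec:pde}. The many-body estimates enter through the following statement, which is proved in \S\ref{sec:second} and \S\ref{sec:limit}.

\begin{thm}\label{limit}
Let $\Psi_N\in\fh_{N,K}$ be unit vectors whose one-particle position densities are tight. Along a subsequence, the marginals of $e^{-itH}\Psi_N$ converge in trace norm, for all $t$ and $k$, to a solution of \eqref{hier} with energy at most $K$.
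\end{thm}

\begin{proof}[Proof of Theorem \ref{uniq}(ii)]
Take real orthonormal functions $\phi_m\in C_c^\infty(\R^2)$ with dense span in $H^1$, and use $c_m=\int\phi_mu\in\C^n$ as coordinates. Each component of the vector field $-i\cH$ is bounded on $\cS_K$; extend it by zero. By \eqref{hier},
\[
\frac d{dt}\int P\,d\mu_t=\int dP(u)[-i\cH(u)]\,d\mu_t
\]
for every polynomial $P$ in the inner products $c_m^*c_{m'}$. By the first fundamental theorem of invariant theory, these are all the $U(n)$-invariant polynomials in the coordinates and their conjugates. Since $\mu_t$ is invariant and $\cH$ is equivariant, averaging over $U(n)$ extends the identity to all polynomials. The coordinates are bounded, so it extends to $C^1$ functions of finitely many of them.

Now apply Theorem \ref{super}. Almost every curve lies in $\cS_K$ for almost every $t$, and is therefore an $L^\infty_tH^1$ solution of \eqref{ax}. By part (i) it is the flow line through its initial point. Negative times are treated in the same way.
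\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $0\le\chi_K\le1$ be continuous, equal to $1$ on $[0,K/2]$ and to $0$ on $[K,\infty)$. Let $\Psi_N^K$ be the normalization of $\chi_K(h)\Psi_N$. By \eqref{tight}, $\varepsilon_K:=\limsup_N\|\Psi_N^K-\Psi_N\|\to0$ as $K\to\infty$.

We first check that the densities of $\Psi^K_N$ are tight. Let $V=N^{-1}\sum_j\phi(z_j)$, where $0\le\phi\le1$ is a smooth cutoff to the exterior of a large ball. The Leibniz rule gives $\|[(h+1)^{-1},V]\|=O(N^{-1})$. By the Stone-Weierstrass theorem, $\|[\chi_K(h),V]\|\to0$. Hence $\ip{\Psi_N^K}{V\Psi_N^K}\lesssim\ip{\Psi_N}{V\Psi_N}^{1/2}+o(1)$, and tightness follows from the convergence of $\gamma^{(1)}_{\Psi_N}$.

Given any subsequence, Theorem \ref{limit} provides a further subsequence and limit measures $\mu_t$ for $\Psi_N^K$. For $0\le Q\le1$,
\[
\Big|\int\Tr Q\gamma_u^{\otimes k}\,d\mu_0-\Tr Q\gamma_{u_0}^{\otimes k}\Big|\le2\varepsilon_K .
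\]
Lemma \ref{bern} gives $\mu_0(U(n)u_0)\ge1-2\varepsilon_K$. By Theorem \ref{uniq}(ii), $\mu_t(U(n)u(t))\ge1-2\varepsilon_K$. The upper limit of the trace norm in Theorem \ref{main} is therefore at most $6\varepsilon_K$. Let $K\to\infty$.
\end{proof}

\section{The Second-Order Energy Estimate}\label{sec:second}

In this section and the next we also use sections over $\Omega_N$ that are not symmetric, and we define $H$ on them in the same way. The collision set has codimension two, and so it has zero $H^1$ capacity. The form domain of $H$ is consequently $\fh^1=\{\Phi\in L^2:\nabla\Phi\in L^2\}$, and $C_c^\infty(\Omega_N)$ is dense in it. For $\Phi\in\fh^1$ we have $|\Phi|\in H^1(\R^{2N})$ and $|\partial|\Phi||\le|\partial\Phi|$ in each direction. Since covariant derivatives commute, density gives
\begin{equation}\label{bochner}
\|\dd_j\Phi\|=\|\nabla_j\Phi\|,\qquad\ip{\dd_i^*\Phi}{\dd_j^*\Phi'}=\ip{\dd_j\Phi}{\dd_i\Phi'}\qquad(\Phi,\Phi'\in\fh^1).
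\end{equation}

\begin{thm}\label{second}
If $\Psi$ is a wave function in the domain of $H$, then $\dd_j\Psi\in\fh^1$ for all $j$, and
\[
\sum_{i,j}\|\nabla_i\dd_j\Psi\|^2=\|H\Psi\|^2 .
\]
In particular, $\|\nabla_i\dd_j\Psi\|^2\le\|H\Psi\|^2/(N(N-1))$ for $i\ne j$.
\end{thm}

\begin{proof}
Once we know that $\dd_j\Psi\in\fh^1$, the identity follows from $H\Psi=\sum_j\dd_j^*\dd_j\Psi$ and \eqref{bochner}. By closure it is enough to consider $\Psi=(H+1)^{-1}F$ with $F\in C_c^\infty(\Omega_N)$ symmetric.

\emph{Step I. (Simple collisions)} Consider a point where $z_1=z_2$ is the only coincidence. Use orthogonal coordinates $(\zeta,Y)$ with $\zeta=(z_1-z_2)/\sqrt2=re^{i\varphi}$. Multiply $\Psi$ by a smooth cutoff near this point, radial in $\zeta$, and write the product in a flat frame. We obtain a function with $f(r,\varphi+\pi,Y)=\sigma f(r,\varphi,Y)$, where $\sigma$ is conjugate to $\sigma_1$. It belongs to the domain of $H_\zeta-\Delta_Y$, where $H_\zeta$ is the Friedrichs Laplacian in $\zeta$ with this boundary condition. The two summands are nonnegative and commute, so $H_\zeta f$ and $\nabla\nabla_Yf$ are in $L^2$.

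By (H1), the angular modes $e^{im\varphi}$ of $f$ have $m\in\alpha+2\mathbb Z$ or $m\in1-\alpha'+2\mathbb Z$. \emph{None of these numbers lies in $(-1,0)$.} On the mode $m$, the operator $H_\zeta$ is diagonalized by the Hankel transform of order $|m|$. For $m\ge0$ and for $m\le-1$, the recurrence relations for Bessel functions give
\[
\dd_\zeta\big(J_{|m|}(pr)e^{im\varphi}\big)=\mp p\,J_{|m+1|}(pr)e^{i(m+1)\varphi}.
\]
Thus $\dd_\zeta f$ is in the form domain, with $\|\nabla_\zeta\dd_\zeta f\|=\|H_\zeta f\|$. Each $\dd_j$ is a linear combination of $\dd_\zeta$ and derivatives in $Y$. Hence $\nabla\dd_j\Psi\in L^2_{\rm loc}(\R^{2N}\setminus\Sigma)$, where $\Sigma$ is the set of points with at least two coincidences.

\emph{Step II. (Multiple collisions)} Put $\eta=\dd_j\Psi-(H+1)^{-1}\dd_jF\in L^2$. On $\Omega_N$ we have $\Delta\eta=\eta$, so $(1-\Delta)|\eta|\le0$ there by Kato's inequality. By Step I, $|\eta|\in H^1_{\rm loc}(\R^{2N}\setminus\Sigma)$. Since the collision set has zero capacity, the inequality holds on $\R^{2N}\setminus\Sigma$.

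The set $\Sigma$ is a finite union of subspaces of codimension four, which we remove one at a time. Cut off a nonnegative test function within distance $\varepsilon$ of one of them. The part cut off is bounded in $H^2$, and the measure of its support tends to zero. Its contribution against $|\eta|\in L^2$ therefore tends to zero. We conclude that $(1-\Delta)|\eta|\le0$ on $\R^{2N}$, which forces $\eta=0$. Thus $\dd_j\Psi=(H+1)^{-1}\dd_jF\in\fh^1$.
\end{proof}

\section{Convergence to the Infinite Hierarchy}\label{sec:limit}

In this section constants may depend on $k$, $K$ and the test operators.

\subsection{The jumps of the frame}

Define the \emph{wall} $\Sigma_{ij}=\{y_i=y_j,\ x_j<x_i\}$. At almost every point of it, the segment from $z_j$ to $z_i$ meets no other particle. Let $\sigma_{ij}$ be the transport along the clockwise exchange of the two particles near that segment. Let $P_i$ exchange the arguments $z_i$ and $z_{k+1}$ of a section, and let $S_i$ exchange the same arguments of a function $\Phi^\flat$.

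\begin{lem}\label{frame}
\textup{(a)} The frame of order $k$ is parallel away from the walls $\Sigma_{ij}$ with $i\le k$ and $i<j$. On such a wall,
\[
U|_{y_i=y_j-0}=U|_{y_i=y_j+0}\,\sigma_{ij}^2,\qquad N(\sigma_{ij}^2-1)=i(a+b\sigma_{ij})+o(1)
\]
in operator norm, uniformly on the wall.

\textup{(b)} If $\Psi$ is symmetric, then permuting $z_1,\dots,z_k$ in $\Psi^\flat$ gives $\sigma_\tau\Psi^\flat+O(N^{-1})|\Psi|$. Here $\sigma_\tau$ braids the parked particles according to the corresponding permutation $\tau$, and does not depend on $\z$.

\textup{(c)} On $\Sigma_{i,k+1}$, in the frame of order $k+1$, we have $(\sigma_{i,k+1}\Phi)^\flat=S_i(P_i\Phi)^\flat+O(N^{-1})|\Phi|$.
\end{lem}

\begin{proof}
Away from the walls, the parking path avoids collisions and depends continuously on $Z$. On $\Sigma_{ij}$ particle $i$ runs into $z_j$, and passing below it differs from passing above it by a clockwise turn. The expansion of $\sigma_{ij}^2$ is checked on the two eigenspaces in (H1). This proves (a).

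In (b) and (c), the two sides differ by transport along a loop in which only tagged particles move. They stay in the union of the half-plane $x<-R$ and thin horizontal strips around their heights. This region is simply connected and contains no other particle. The loop is therefore a braid of the parked particles alone. It is determined by the permutation and by the relative order of the tagged coordinates, so it belongs to a finite list independent of $N$. In (c) it is a pure braid, and in (b) it is $\sigma_\tau$ times a pure braid. A pure braid is a product of conjugates of the $\sigma_j^{\pm2}$, each of which is $1+O(N^{-1})$.
\end{proof}

\subsection{Estimates on the walls}

Let $\Psi,\Psi'\in\fh_{N,K}$ be unit vectors, fix $i\le k$, and use the frame of order $k+1$. Let $\Phi$ be one of $\Psi,\Psi',\dd_i\Psi,\dd_{k+1}\Psi$. Call an index $m$ \emph{good} for $\Phi$ unless $\Phi=\dd_m\Psi$. Theorem \ref{second} and the one-dimensional Sobolev inequality give
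\begin{equation}\label{good}
\|\Phi\|+\|\nabla_m\Phi\|+\big\|\sup_{y_m}|\Phi|\big\|_{L^2(\R^{2N-1})}\lesssim1\qquad(m\text{ good}).
\end{equation}
For $m\le k+1$ and $|s|\le1$ put $n_s=N^{-1}\#\{j\ne m:|y_j-y_m|\le|s|\}$. Every $j>k+1$ is good, so $\|\mathbf 1(|y_j-y_m|\le|s|)\Phi\|\lesssim|s|^{1/2}$ for those $j$. Hence
\begin{equation}\label{count}
\|n_s\Phi\|\lesssim|s|^{1/2}+N^{-1}.
\end{equation}
A shift of $y_m$ by $s$ crosses at most $Nn_s$ walls. Lemma \ref{frame}(a) thus gives the pointwise bound
\begin{equation}\label{shift}
|\Phi^\flat(y_m+s)-\Phi^\flat(y_m)|\le\Big|\int_0^s|\partial_{y_m}\Phi|(y_m+s')\,ds'\Big|+Cn_s|\Phi|(y_m).
\end{equation}
For good $m$, the right-hand side has $L^2$ norm $O(|s|^{1/2}+N^{-1})$. Finally, put
\[
\omega_s=\mathbf 1(x_{k+1}<x_i)\,\delta(y_i-y_{k+1}-s).
\]

\begin{lem}\label{wall}
Let $\Phi_1,\Phi_2$ be sections as above, at most one of which is a derivative. Let $\Xi$ be $\Phi_2^\flat$ or $S_i\Phi_2^\flat$, and let $Q$ be a test operator in $z_1,\dots,z_k$. Then $G(s)=\ip{\Phi_1^\flat}{Q\omega_s\Xi}$ satisfies
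\[
|G(s)|\lesssim1,\qquad|G(s)-G(0)|\lesssim|s|^{1/2}+N^{-1}\qquad(|s|\le1),
\]
where either one-sided trace may be used at $s=0$.
\end{lem}

\begin{proof}
The kernel of $Q$ is bounded and compactly supported. By Cauchy-Schwarz, such a pairing, even with absolute values inside, is bounded by the $L^2$ norm of the left factor times the $L^2$ norm of the right factor on the wall. At least one of the variables $y_i,y_{k+1}$ of $\Xi$ corresponds to a good index, so \eqref{good} gives the first bound.

To compare $G(s)$ with $G(0)$, shift that variable and keep the other one fixed. We shift $y_i$ whenever it is good, and this changes the kernel of $Q$ by $O(s)$. Otherwise we shift $y_{k+1}$. In that case $\Phi_1$ is not a derivative, so the shift changes $\Phi_1^\flat$ by $O(|s|^{1/2}+N^{-1})$ in $L^2$.

It remains to estimate the change of $\Xi$, using \eqref{shift}. The first term has norm $O(|s|^{1/2})$ on the wall, by Cauchy-Schwarz in $s'$. In the second term, $n_s$ is on the wall a function of $z_{k+1},\dots,z_N$ alone, up to $O(N^{-1})$. It therefore commutes with $Q$. Move it to the left factor, and use \eqref{count} there and \eqref{good} on the right.
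\end{proof}

Define
\[
\sW_i\Phi=\omega_0\big(a\Phi^\flat+bS_i(P_i\Phi)^\flat\big).
\]
Note that $P_i$ fixes $\Psi$ and exchanges $\dd_i\Psi$ with $\dd_{k+1}\Psi$.

\begin{lem}\label{ibp}
For a test operator $Q$ in $z_1,\dots,z_k$, uniformly over unit vectors $\Psi,\Psi'\in\fh_{N,K}$,
\begin{equation}\label{first}
\ip{\Psi^\flat}{Q(\dd_i\Psi)^\flat}=\ip{\Psi^\flat}{Q\dd_i\Psi^\flat}-\ip{\Psi^\flat}{Q\sW_i\Psi}+o(1)
\end{equation}
and
\begin{equation}\label{BBGKY}
\begin{split}
\ip{\Psi'^\flat}{Q(H\Psi)^\flat}={}&(N-k)\ip{(\dd_{k+1}\Psi')^\flat}{Q(\dd_{k+1}\Psi)^\flat}\\
&+\sum_{i=1}^k\Big[\ip{\Psi'^\flat}{Q\dd_i^*(\dd_i\Psi)^\flat}-\ip{\Psi'^\flat}{Q\sW_i\dd_i\Psi}\\
&\qquad+\ip{\Psi'^\flat}{Q\sW_i\dd_{k+1}\Psi}-\ip{\sW_i\Psi'}{Q(\dd_{k+1}\Psi)^\flat}\Big]+o(1).
\end{split}
\end{equation}
The sum over $i$ is $O(1)$.
\end{lem}

\begin{proof}
Work first in the frame of order $k$. For $i\le k$ and $j>i$ let
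\[
W_{ij}\Phi=-i\,\mathbf 1(x_j<x_i)\,\delta(y_i-y_j)\big((\sigma_{ij}^2-1)\Phi\big)^\flat ,
\]
with the frame taken from the side $y_i>y_j$. Both $\dd$ and $\dd^*$ contain $\partial_y$ with coefficient $i$. If $\mathsf e$ denotes either of them, Lemma \ref{frame}(a) gives, in distributions,
\begin{align*}
(\mathsf e_i\Phi)^\flat&=\mathsf e_i\Phi^\flat-\sum_{j>i}W_{ij}\Phi+\sum_{j<i}W_{ji}\Phi&&(i\le k),\\
(\mathsf e_j\Phi)^\flat&=\mathsf e_j\Phi^\flat+\sum_{i\le k}W_{ij}\Phi&&(j>k).
\end{align*}
Insert the first formula into the left side of \eqref{first}. For \eqref{BBGKY}, apply the formulas to $H\Psi=\sum_j\dd_j^*(\dd_j\Psi)$. When $j>k$, integrate by parts in $z_j$ and apply the second formula to $\Psi'$ as well. The two factors jump at different heights for almost all values of their tagged variables, so the product rule applies. These manipulations are valid for sections in $C_c^\infty(\Omega_N)$. They extend to $\fh^1$ by continuity of traces, and $\dd_j\Psi\in\fh^1$ by Theorem \ref{second}.

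Each wall contributes $O(N^{-1})$, as in the first part of Lemma \ref{wall}. We may thus drop the walls between two tagged particles. By symmetry, the $N-k$ indices $j>k$ contribute equally. Take $j=k+1$ and pass to the frame of order $k+1$. By Lemma \ref{frame}(a) and (c), we may replace $(N-k)W_{i,k+1}$ by $\sW_i$ with error $o(1)$. The last assertion follows from Lemma \ref{wall}, since $Q\dd_i^*$ is again a test operator.
\end{proof}

For self-adjoint $Q$, let $\widetilde Q$ be the operator on $\fh_{N,K}$ with form $\ip{\Psi'^\flat}{Q\Psi^\flat}$. The first term on the right of \eqref{BBGKY} is a Hermitian form. Therefore
\begin{equation}\label{comm}
\|[\widetilde Q,H]\|\lesssim1\quad\text{on }\fh_{N,K}.
\end{equation}

\subsection{Proof of Theorem \ref{limit}}

\emph{Step I. (Compactness)} For a smooth cutoff $\phi$, the expectation of $\phi(z_1/R)$ has time derivative $O(R^{-1})$. The position densities are thus tight at each time. The frame does not jump in $x_1$, and \eqref{shift} controls translations in $y_1$. Hence $\gamma^{(1)}$ is also tight in frequency. By Lemma \ref{frame}(b), $\gamma^{(k)}$ is permutation invariant up to $O(N^{-1})$ in trace norm. So for each $t$ and $k$ the marginals form a precompact sequence in trace norm. By \eqref{comm}, the functions $\Tr Q\gamma^{(k)}(t)$ are uniformly Lipschitz in $t$. A subsequence therefore converges for all $t$ and $k$.

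Theorem \ref{dF} applies to the limit. By (H2) and Lemma \ref{frame}(b), the limit of $\gamma^{(n+1)}$ vanishes on antisymmetric functions. Thus $\Tr\wedge^{n+1}\gamma=0$ for almost every $\gamma$, which means that $\gamma=\gamma_u$ for a unit vector $u\in L^2(\R^2;\C^n)$. Lift the de Finetti measure to the invariant measure $\mu_t$, using Haar measure on each $U(n)$-orbit. In Steps II and III we fix $t$ and write $\Psi=e^{-itH}\Psi_N$ and $\mu=\mu_t$.

\emph{Step II. (The Gauss law)} Let $\delta_\varepsilon\ge0$ be a compactly supported approximate identity on $\R$ with nonnegative Fourier transform. By \eqref{good}, $\int\delta_\varepsilon(y_1-y_2)|\Psi|^2\lesssim1$. Also $\|\partial_{x_1}\Psi^\flat\|^2\le K$. Writing $\varrho_u(y)=\int|u|^2dx$, we obtain from Fatou's lemma
\begin{equation}\label{apriori}
\int\big(\|\varrho_u\|_{L^2(\R)}^2+\|\partial_xu\|_2^2\big)\,d\mu<\infty .
\end{equation}
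For almost every $u$, then, $uu^*\in L^2_yL^1_x$ and $\|Au\|_{L^1_yL^2_x}\lesssim\|\varrho_u\|_2$. In particular $v=\dd u-Au$ is a well-defined distribution.

In \eqref{first}, replace $\omega_0$ by the bounded function $\int\delta_\varepsilon(s)\omega_s\,ds$. By Lemma \ref{wall} the error is $O(\varepsilon^{1/2}+N^{-1})$. We can now let $N\to\infty$. Contracting the second factor of
\[
a\,u(z_i)\otimes u(z_{k+1})+b\,u(z_{k+1})\otimes u(z_i)
\]
with $u(z_{k+1})$ gives $L(uu^*)(z_{k+1})\,u(z_i)$. Integration in $z_{k+1}$ turns this into $(\delta_\varepsilon*_yA)u$. As $\varepsilon\to0$, the latter tends to $Au$ in $L^1_yL^2_x$, and \eqref{apriori} allows dominated convergence. Therefore
\begin{equation}\label{gauss}
\ip{\Psi^\flat}{Q(\dd_i\Psi)^\flat}\longrightarrow\int\ip{u^{\otimes k}}{Q\,u^{\otimes k}[i:v]}\,d\mu
\end{equation}
for all $k$, all $i\le k$ and all test operators $Q$.

\emph{Step III. (The energy bound)} Let $Q\ge0$ be a test operator in $z_1,\dots,z_k$ and put $F(u)=\Tr Q\gamma_u^{\otimes k}$. By \eqref{comm} and polynomial approximation, $\|[\widetilde Q,(K-h)^{1/2}]\|\to0$. Hence $\Re\ip{\Psi}{\widetilde Q(K-h)\Psi}\ge-o(1)$. Dividing \eqref{BBGKY} by $N$, we find
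\[
\limsup_{N\to\infty}\ip{(\dd_{k+1}\Psi)^\flat}{Q(\dd_{k+1}\Psi)^\flat}\le K\int F\,d\mu .
\]
Let $T$ be a test operator in $z_{k+1}$. Expand $\|Q^{1/2}((\dd_{k+1}\Psi)^\flat-T\Psi^\flat)\|^2\ge0$ and use \eqref{gauss} with $k+1$ in place of $k$. This gives
\[
\int F(u)\big(K-e_T(u)\big)\,d\mu\ge0,\qquad e_T(u):=2\Re\ip{Tu}{v}-\|Tu\|_2^2 .
\]
The function $e_T$ is invariant and $\mu$-integrable. By strong approximation the inequality holds for all bounded $Q\ge0$, so Lemma \ref{bern} gives $e_T\le K$ almost everywhere. By separability, the exceptional set can be chosen independent of $T$.

Let $V_u\subset\C^n$ be the smallest subspace in which $u$ takes its values almost everywhere. The functions $Tu$ exhaust $C_c^\infty(\R^2;V_u)$, and the distribution $v$ takes values in $V_u$. Hence $\|v\|_2^2\le K$. Together with \eqref{apriori}, this gives $D_yu\in L^2$. The map $y\mapsto u(\cdot,y)\in L^2_x$ is then locally absolutely continuous, and $\varrho_u'=2\Re\int u^*D_yu\,dx\in L^1$. So $\varrho_u$ and $A$ are bounded, and $u\in H^1$. We have shown that $\mu(\cS_K)=1$.

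\emph{Step IV. (The equation)} Both sides of \eqref{gauss} are now bounded by $\sqrt K\|Q\|$, so \eqref{gauss} holds for compact $Q$. It then holds for bounded $Q$. Indeed, trace norm convergence lets us insert a finite rank projection next to $\Psi^\flat$ with a uniformly small error.

Take $\Psi'=\Psi$ in \eqref{BBGKY}, smooth the three wall terms as in Step II, and let $N\to\infty$. Write $u,v$ for values at $z_i$ and $u',v'$ for values at $z_{k+1}$. The three terms lead to the following contractions in the second factor:
\[
\begin{array}{lll}
a\,v\otimes u'+b\,u'\otimes v&\text{with }u'&\text{gives }L(u'u'^*)v,\\
a\,u\otimes v'+b\,v'\otimes u&\text{with }u'&\text{gives }L(v'u'^*)u,\\
a\,u\otimes u'+b\,u'\otimes u&\text{with }v'&\text{gives }L(u'v'^*)u.
\end{array}
\]
The products $uu^*$ and $vu^*$ are bounded in $L^2_yL^1_x$ on $\cS_K$, so we may remove the smoothing. The $i$th bracket in \eqref{BBGKY} converges to the $\mu_t$-integral of
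\[
\ip{u^{\otimes k}}{Q\,u^{\otimes k}[i:\dd^*v-\sA(u,u)v+\sA(v,u)u]}-\ip{u^{\otimes k}[i:\sA(u,v)u]}{Q\,u^{\otimes k}}.
\]
For self-adjoint $Q$, its imaginary part is $\Im\ip{u^{\otimes k}}{Q\,u^{\otimes k}[i:\cH(u)]}$, and the first term on the right of \eqref{BBGKY} is real. Since $\frac d{dt}\Tr Q\gamma^{(k)}_\Psi=2\Im\ip{\Psi^\flat}{Q(H\Psi)^\flat}$, bounded convergence in $t$ yields \eqref{hier}. \qed

\section{Construction of the Initial Data}

In this section we work with Example \ref{ex}. For a dense class of fields we first write down a discontinuous wave function that has the right marginals and satisfies \eqref{tight}. We then use Theorem \ref{main} itself to reach general fields with bounded energy.

\subsection{Regular fields}

For $u\in C_c^\infty(\R^2;\C^n)$, define the holonomy $M(y)\in U(n)$ by
\[
M'=ibM\int uu^*dx,\qquad M(-\infty)=1 .
\]
Call a normalized $u\in C_c^\infty$ \emph{regular} if, in some orthonormal basis $e_1,\dots,e_n$, there are heights $s_0<\dots<s_n$ with the following properties.
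\begin{itemize}
\item The support of $u$ lies in $\{y>s_0\}$ and avoids the lines $y=s_c$.
\item In the strip $s_{c-1}<y<s_c$, the field is a multiple of $e_c$ with mass $m_c$, where $2\pi/b>m_1>\dots>m_n>0$.
\item The spectrum of $M(y)$ is simple for all $y\ge s_n$.
\end{itemize}

\begin{lem}\label{dense}
Regular fields are dense among normalized fields for the norm $\|u\|_{H^1}+\||z|u\|_2$.
\end{lem}

\begin{proof}
Let $u\in C_c^\infty$ have mass $1-\varepsilon$ and holonomy $M$. Unitary matrices with a repeated eigenvalue form a finite union of submanifolds of codimension at least three. So the set of $M_0\in U(n)$ for which $M_0M(y)$ has a repeated eigenvalue for some $y$ is null. It is also invariant under scalar phases. Hence there is a positive definite matrix $m$ of trace $\varepsilon$ such that $e^{ibm}$ lies outside it. Diagonalize $m$, and add below the support of $u$ one bump of fixed shape for each eigenvector, with the eigenvalue as its mass. The bumps have norm $O(\sqrt\varepsilon)$, and above them the new holonomy is $e^{ibm}M(y)$.
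\end{proof}

Fix a regular $u$. Write $M=Ge^{i\xi}G^*$ with smooth $G(y)\in U(n)$ and $\xi=\operatorname{diag}(\xi_1,\dots,\xi_n)$, where $\xi(-\infty)=0$ and $G$ is diagonal for $y\le s_n$. By continuity,
\begin{equation}\label{alcove}
\xi_1>\dots>\xi_n>\xi_1-2\pi\qquad(y\ge s_n),
\end{equation}
with gaps bounded below. Put $f=G^*u$ and $\varrho(y)=\int ff^*dx$. The equation for $M$ becomes
\[
[G^*G',e^{i\xi}]+i\xi'e^{i\xi}=ibe^{i\xi}\varrho .
\]
Its diagonal gives $\xi_c'=b\varrho_{cc}$, and its other entries determine the off-diagonal part of $G^*G'$. We can prescribe the diagonal part by multiplying $G$ on the right by diagonal phases. We thus arrange that
\begin{equation}\label{Kdef}
G'=-G\mathsf K,\qquad\mathsf K=\frac b2\Big(i\varrho-\frac in\Tr\varrho+\big(t_{cc'}\varrho_{cc'}\big)_{c,c'}\Big).
\end{equation}
Here $t_{cc'}(y)=\cot\frac12(\xi_c-\xi_{c'})$ if $c\ne c'$ and both colors are active, and $t_{cc'}=0$ otherwise. The \emph{active} colors are $1,\dots,c$ in the $c$th strip, and all colors above $s_n$. The $t_{cc'}$ are bounded.

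\subsection{A discontinuous condensate}

When the heights are distinct, transport the particles to a fixed configuration on the $y$-axis without changing their vertical order. In this \emph{ordered frame}, a wave function is a function on $\{y_1<\dots<y_N\}$ with values in the representation space. When the $j$th particle rises past the next one on its left, a parallel section is multiplied by $\sigma_j$. When it passes on the right, the factor is $\sigma_j^{-1}$. Define
\[
\Psi^0=\Pi\,f(z_1)\otimes\dots\otimes f(z_N),
\]
where $\Pi$ projects onto the admissible words. Extend $T_j$ to a unitary on $(\C^n)^{\otimes N}$ by \eqref{wenzl} if $[d]\ne0$, and by the flip of the two letters otherwise. The extension commutes with $\Pi$.

The weights $\prod_j|f_{c_j}(z_j)|^2$ describe $N$ independent colored points. Call a word \emph{$\eta$-typical} if all its letters are active at their heights and, for every $y$, the weight of the letters below height $y$ is within $\eta N$ of $N\xi(y)/b$. By Hoeffding's inequality, atypical words have exponentially small probability. This remains true if we condition on a bounded number of the points. For small $\eta$ and large $N$, typical words in the support are admissible, by \eqref{alcove} and the ordering of the $m_c$. Hence omitting $\Pi$ changes $\Psi^0$ by $o(1)$ in $L^2$.

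Let $P$ be the flip on $\C^n\otimes\C^n$. Since $N\theta\to b/2$ and $q^d/[d]=\sin\theta\,(\cot d\theta+i)$, formula \eqref{wenzl} gives, on $\eta$-typical words and for two adjacent letters at height $y$,
\begin{equation}\label{Rexp}
P\sigma_j=e^{\theta X(y)}+O(\eta/N)+o(1/N),\qquad X=iP-\frac in+r,\qquad r\,e_c\otimes e_{c'}=t_{c'c}\,e_{c'}\otimes e_c .
\end{equation}
The matrix $X(y)$ is bounded and anti-Hermitian.

\begin{lem}\label{cond}
For every $k$, $\gamma^{(k)}_{\Psi^0}\to\gamma_u^{\otimes k}$ in trace norm.
\end{lem}

\begin{proof}
After parking, raise the tagged particles above all the others, particle $1$ highest, and pass to the ordered frame. This further transport does not depend on $\z$, so it does not affect the marginals. In total, each tagged particle in turn rises to the top, on the left of the particles above it. Attach the tensor factors to the particles. Then passing particle $j$ acts by $R_j=P\sigma$ on the tagged letter and the $j$th letter. We omit $\Pi$.

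Each $R_j$ preserves the total weight of the two letters. During the ascent, the weight of the untagged letters below any height therefore changes by a bounded amount, and all letters remain active. So $\eta$-typical words stay $2\eta$-typical. By \eqref{Rexp} and telescoping, we may replace all $R_j$ by $e^{\theta X(y_j)}$, with an error $O(\eta)+o(1)$ in $L^2$. Here $\eta>0$ is arbitrary.

Put $\phi_j=f(z_j)/|f(z_j)|$, and let $\mathsf K_j$ be the expectation of $X(y_j)$ in the state $\phi_j$ of its second factor. For a unit vector $\chi\in\C^n$,
\[
e^{\theta X(y_j)}\chi\otimes\phi_j=(e^{\theta\mathsf K_j}\chi)\otimes\phi_j+\epsilon_j+O(N^{-2}),\qquad\epsilon_j\in\C^n\otimes\phi_j^\perp,\quad|\epsilon_j|\lesssim N^{-1}.
\]
Later steps do not touch the $j$th factor. The contributions of the $\epsilon_j$ are thus mutually orthogonal, and their sum is $O(N^{-1/2})$. By the Glivenko-Cantelli theorem, $\sum_{y_j\le y}\theta\mathsf K_j\to\int_{-\infty}^y\mathsf K$ in probability, uniformly in $y$. These sums have uniformly bounded variation. Hence the ordered product of the $e^{\theta\mathsf K_j}$ converges to the propagator of $\chi'=\mathsf K\chi$ from the height $y$ of the tagged particle to $+\infty$. By \eqref{Kdef}, this propagator is $G(\infty)^*G(y)$.

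Up to $o(1)$ in $L^2$, the ascent therefore replaces the tagged factor $f(z)$ by $G(\infty)^*u(z)$ and leaves the other factors unchanged. Repeating this $k$ times proves the lemma.
\end{proof}

\begin{lem}\label{smooth}
The sequence $\Psi^0$ satisfies \eqref{tight}.
\end{lem}

\begin{proof}
For fixed $0<\varepsilon<1$ and large $N$, we construct a wave function $\Phi$ with
\begin{equation}\label{goal}
\|\Phi-\Psi^0\|\lesssim\varepsilon,\qquad\|\nabla\Phi\|^2\lesssim N/\varepsilon .
\end{equation}
This suffices, since then $\|\mathbf 1(H>KN)\Psi^0\|\lesssim\varepsilon+(\varepsilon K)^{-1/2}$.

We have $|\Psi^0|\le\prod_j|f(z_j)|$. Away from the hyperplanes $y_i=y_j$ the section is smooth, and its classical derivative $\nabla_j\Psi^0$ is bounded in $L^2$. Let $\mathsf j_{ij}$ be the size of its jump across $y_i=y_j$. It is at most the norm of $\sigma^{\pm1}-P$ applied to the tensor product. By \eqref{Rexp} and the bound on atypical words,
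\begin{equation}\label{jump}
\int\mathsf j_{ij}^2\prod_{m\notin I}dz_m\lesssim N^{-2}\prod_{m\in I}|f(z_m)|^2\qquad\text{if }\{i,j\}\subset I,\ |I|\le4 .
\end{equation}

\emph{Step I. (A random shear)} Put $\rho=\varepsilon/N$. Let $s(x)$ be the piecewise linear function whose values on $\rho\mathbb Z$ are independent and uniform in $[-\rho,\rho]$. Write $l(x)=\min(\rho,|x|)$. Then $|s(x)-s(x')|\le2l(x-x')$. One of the independent values enters this difference with a coefficient of size $\gtrsim l(x-x')/\rho$. The density of the difference at $y$ is therefore $\lesssim\mathsf k(x-x',y)$, where
\[
\mathsf k(x,y)=l(x)^{-1}\mathbf 1(|y|\le2l(x)).
\]
Let $Z^s$ be obtained by applying $(x,y)\mapsto(x,y+s(x))$ to every particle. The path $Z^{\tau s}$, $0\le\tau\le1$, has no collisions. Let $\Psi^s(Z)$ be $\Psi^0(Z^s)$ transported back along it, and put $\Phi_1=\mathbb E\Psi^s$. The shears preserve Lebesgue measure.

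Along the path, the classical derivatives contribute $O(N\rho)$ to $\|\Psi^s-\Psi^0\|$. The rest is at most the sum of the jumps met on the way. Bound the square of this sum by the sum of the squares, times the number of pairs whose heights are within $2\rho$. For each pair, change variables to the crossing time and the crossing configuration; the Jacobian is at most $2\rho$. By \eqref{jump}, the integral is $\lesssim N^2\rho\cdot N^{-2}(1+N^2\rho)$. Hence $\|\Phi_1-\Psi^0\|\lesssim\varepsilon$ for large $N$.

\emph{Step II. (The gradient)} Since $|s'|\le2$, the classical derivatives contribute $O(1)$ to $\|\nabla_j\Phi_1\|$. After averaging, the jumps contribute a measure whose density is at most a constant times
\[
\mathsf a_j(Z)=\sum_{i\ne j}\mathbb E\big[\delta(y_i^s-y_j^s)\,\mathsf j_{ij}(Z^s)\big].
\]
This function is locally bounded on $\Omega_N$. By Cauchy-Schwarz,
\[
\mathsf a_j(Z)^2\lesssim\sum_{m\ne j}\mathsf k(z_m-z_j)\sum_{i\ne j}\mathbb E\big[\delta(y_i^s-y_j^s)\,\mathsf j_{ij}(Z^s)^2\big].
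\]
Integrate over the set where all distances exceed $r_0=\rho e^{-N}$, and change variables to $Z^s$. On this set, $\mathsf k$ is bounded by the function $l(x)^{-1}\mathbf 1(|y|\le4l(x),\,|x|\ge r_0/3)$ of the new variables. By \eqref{jump}, the terms with $m\ne i$ contribute $O(1)$ in total. Those with $m=i$ contribute
\[
\lesssim\frac1N\int_{r_0/3}^C\frac{dx}{l(x)}\lesssim\frac1N\Big(\frac1\rho+N\Big)\lesssim\frac1\varepsilon .
\]

\emph{Step III. (Collisions)} Let $\phi(r)$ be $N^{-1}\log(r/r_0)$ truncated to $[0,1]$. Put $\chi=\min_{i<j}\phi(|z_i-z_j|)$ and $\Phi=\chi\Phi_1$. The two-particle density of $\Phi_1$ is bounded and supported in a fixed compact set. Hence
\[
\|(1-\chi)\Phi_1\|^2\lesssim N^2\rho^2=\varepsilon^2,\qquad\|(\nabla\chi)\Phi_1\|^2\lesssim N^2\int_{r_0}^\rho\frac{dr}{N^2r}=N .
\]
Together with Steps I and II, this proves \eqref{goal}.
\end{proof}

\subsection{Proof of Theorem \ref{data}}

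We need the pseudoconformal identity
\begin{equation}\label{lens}
\big\|\nabla\big(e^{-i|Z|^2/4}e^{-iH}\Psi\big)\big\|=\tfrac12\||Z|\Psi\| .
\end{equation}
By closure it is enough to take $\Psi\in C_c^\infty(\Omega_N)$. Put $\Psi_t=e^{-itH}\Psi$, $I(t)=\|Z\Psi_t\|^2$ and $p(t)=\Im\ip{Z\Psi_t}{\nabla\Psi_t}$. Truncating the weight shows that $I$ is finite and $I'=4p$. The unitary dilations $\mathcal U_\lambda\Psi=\lambda^N\Psi(\lambda\,\cdot)$, defined by transport along rays, satisfy $H\mathcal U_\lambda=\lambda^2\mathcal U_\lambda H$. Therefore
\[
\ip{\Psi_t}{\mathcal U_\lambda\Psi_t}=\ip{\Psi}{\mathcal U_\lambda e^{it(\lambda^2-1)H}\Psi}.
\]
Differentiating at $\lambda=1$ gives $p(t)=p(0)+2t\|\nabla\Psi\|^2$. It follows that $\|(Z+2it\nabla)\Psi_t\|^2=I-4tp+4t^2\|\nabla\Psi\|^2$ is constant. Comparing $t=0$ and $t=1$ gives \eqref{lens}.

Now let $u$ solve \eqref{ax} with $u(1)=e^{i|z|^2/4}u_0\in H^1$. The continuity equation and conservation of energy give $|z|u(0)\in L^2$. By Lemma \ref{dense}, choose solutions $u^m$ with regular data $u^m(0)$ converging to $u(0)$ in the weighted norm. Theorem \ref{uniq}(i) gives $u^m(1)\to u(1)$ in $L^2$. Let $\Psi^{0,m}_N$ be the normalized wave function $\Psi^0$ built from $u^m(0)$, and put
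\[
\Psi_N^m=e^{-i|Z|^2/4}e^{-iH}\Psi_N^{0,m}.
\]
By Lemmas \ref{cond} and \ref{smooth} and Theorem \ref{main}, its marginals converge as $N\to\infty$ to those of the condensate $e^{-i|z|^2/4}u^m(1)$. These condensates tend to $u_0$ in $L^2$. By \eqref{lens},
\[
\limsup_{N\to\infty}N^{-1}\|\nabla\Psi_N^m\|^2\le\tfrac14\||z|u^m(0)\|_2^2,
\]
which is bounded in $m$. A diagonal sequence $\Psi_N^{m(N)}$ has the required properties. \qed

\section{Multilinear Estimates and Wellposedness}\label{sec:pde}

This section proves Theorem \ref{uniq}(i) and does not use the many-body results. Put $X=L^2_yL^\infty_x$, $X_1=L^1_yL^\infty_x$ and $Y=L^\infty_yL^2_x$. Then $H^1\subset Y$, and Cauchy-Schwarz gives
\begin{equation}\label{bil}
\|\sA(f,f')\|_X+\|\sA(f',f)\|_X\lesssim\|f\|_2\|f'\|_Y,\quad
\|\sA(f,f')\|_\infty\lesssim\|f\|_Y\|f'\|_Y,\quad
\|Mf\|_2\le\|M\|_X\|f\|_Y .
\end{equation}
Since $\partial_y|u|^2=2\Re u^*D_yu$, we also have
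\begin{equation}\label{coer}
\|u\|_Y^2\le\|u\|_2\|D_yu\|_2,\qquad\|\nabla u\|_2\lesssim(1+\|u\|_2^2)E(u)^{1/2}.
\end{equation}
With $B=L(uu^*)$, equation \eqref{ax} reads $i\partial_tu=\mathsf h_uu$, where
\[
\mathsf h_u=-\Delta-2iA\partial_y-i(\partial_yA)+A^2+A_0+2B
\]
is symmetric on $H^1$. By \eqref{bil}, $A\in L^\infty$ and $\partial_yA,A_0\in X$. The map $u\mapsto\cH(u)+\Delta u$ is Lipschitz from bounded subsets of $H^1$ to $L^2$.

An $L^\infty_tH^1$ solution satisfies the continuity equation
\[
\partial_t(uu^*)+i[A_0,uu^*]+\partial_xJ_x+\partial_yJ_y+i[A,J_y]=0 .
\]
Apply $\partial_x^{-1}L$, and use $L[M,M']=[M,LM']$, $\partial_xA=B$ and $\partial_xA_0=-LJ_y$. This gives the last equation of \eqref{CSS}:
\begin{equation}\label{Fty}
\partial_tA-\partial_yA_0+i[A_0,A]=-LJ_x .
\end{equation}

\subsection{Uniqueness and continuous dependence}

Let $u,\tilde u$ be two solutions bounded in $H^1$ on a time interval. Constants may depend on this bound. Put $w=u-\tilde u$, $\eta=\|w\|_2$ and $\Lambda=\log(e^4+\eta^{-1})$. The prefix $\delta$ denotes the difference of a quantity for $u$ and for $\tilde u$. A direct estimate for $w$ loses a derivative in $y$. We recover it by a linearized change of gauge.

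Let $\Gamma=(\lambda^2-\Delta)^{-1}$. The kernels of $\Gamma$ and $\nabla\Gamma$ lie in $L^1\cap L^2_yL^1_x$. Both operators therefore map $X$ to $X\cap L^\infty$ and $X_1$ to $X$. By scaling, $\|\nabla\Gamma\|_{X\to L^\infty}\lesssim\lambda^{-1/2}$. Define
\[
\Theta=-\Gamma\partial_y\delta A,\qquad\zeta=w+i\Theta\tilde u .
\]
Since $\|\delta A\|_X\lesssim\eta$, we have $\|\Theta\|_\infty\lesssim\lambda^{-1/2}\eta$. Fix $\lambda$ so large that $\frac12\eta\le\|\zeta\|_2\le2\eta$.

\begin{lem}\label{log}
If $\|F\|_1\lesssim\eta$ and $\|F\|_{3/2}\lesssim1$, then
\[
\|(\nabla\Gamma F)\tilde u\|_2+\|\nabla\Gamma\delta B\|_\infty+\|\delta B\,\tilde u\|_2\lesssim\eta\Lambda .
\]
\end{lem}

\begin{proof}
We use $\|\phi\|_p\lesssim\sqrt p\,\|\phi\|_{H^1}$ for $p\ge2$. The kernel of $\nabla\Gamma$ is $O(|z|^{-1})$ and decays exponentially. Split it at the radius $e^{-3\Lambda}$ into an inner part $\kappa_1$ and an outer part $\kappa_2$. Then $\|\kappa_1\|_{3/2}\lesssim\eta$ and $\|\kappa_2\|_{2\Lambda/(\Lambda-2)}\lesssim\sqrt\Lambda$. H\"older's inequality gives
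\[
\sup_z\|\kappa_2(\cdot-z)\phi\|_2\lesssim\Lambda\|\phi\|_{H^1}.
\]
This bounds the outer part of the first term, by Minkowski's inequality. It also bounds the outer part of the second, since $|\delta B|\lesssim|w|(|u|+|\tilde u|)$. The inner parts are at most $\|\kappa_1\|_{3/2}\|F\|_{3/2}\|\tilde u\|_6$ and $\|\kappa_1\|_{3/2}\|\delta B\|_3$. Finally, the third term is
\[
\lesssim\|w\|_{2\Lambda/(\Lambda-2)}\big(\|u\|_{2\Lambda}+\|\tilde u\|_{2\Lambda}\big)^2\lesssim\eta^{1-2/\Lambda}\Lambda\lesssim\eta\Lambda .\qedhere
\]
\end{proof}

\begin{lem}\label{diff}
We have $\|(i\partial_t-\mathsf h_u)\zeta\|_2\lesssim\eta\Lambda$.
\end{lem}

\begin{proof}
The definition of $\Theta$ gives
\[
\Delta\Theta-\partial_y\delta A=\lambda^2\Theta,\qquad\partial_x\Theta=-\Gamma\partial_y\delta B,\qquad\partial_y\Theta-\delta A=\Gamma\partial_x\delta B-\lambda^2\Gamma\delta A .
\]
All three are $O(\eta\Lambda)$ in $L^\infty$, by Lemma \ref{log}. A direct computation yields
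\begin{align*}
(i\partial_t-\mathsf h_u)\zeta={}&2i(\partial_x\Theta)\partial_x\tilde u+2i(\partial_y\Theta-\delta A)\partial_y\tilde u+i(\Delta\Theta-\partial_y\delta A)\tilde u+\big(\delta(A^2)+2\delta B\big)\tilde u\\
&+i\Theta(\cH(\tilde u)+\Delta\tilde u)-i(\mathsf h_u+\Delta)(\Theta\tilde u)+(\delta A_0-\partial_t\Theta)\tilde u .
\end{align*}
By \eqref{bil} and Lemma \ref{log}, every term but the last is $O(\eta\Lambda)$ in $L^2$. For the last one, \eqref{Fty} gives
\begin{equation}\label{A0}
\delta A_0-\partial_t\Theta=\Gamma\big(\lambda^2\delta A_0+L(\partial_x\delta J_y-\partial_y\delta J_x)-i\partial_y\delta[A_0,A]\big).
\end{equation}
Call a function \emph{acceptable} if it is a sum of terms that are $O(\eta)$ in $X$ and of terms $\nabla\Gamma F$ with $F$ as in Lemma \ref{log}. It suffices to show that \eqref{A0} is acceptable.

Moving the derivatives off $w$, we write, for $\mu=x,y$,
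\[
\delta J_\mu=\partial_\mu m+r_\mu,\qquad m=i(\tilde uw^*-wu^*),\qquad r_\mu=2i\big(w\,\partial_\mu u^*-(\partial_\mu\tilde u)w^*\big)+\delta(A_\mu uu^*+uu^*A_\mu).
\]
Here $\|r_\mu\|_1\lesssim\eta$ and $\|r_\mu\|_{3/2}\lesssim1$. The function $m$ drops out of the curl, so the middle term of \eqref{A0} is acceptable. Next, $\delta A_0=\partial_yp+q$, where $p=-\partial_x^{-1}Lm$ and $q=-\partial_x^{-1}Lr_y$ satisfy
\[
\|p\|_X+\|q\|_{X_1}\lesssim\eta,\qquad\|p\|_\infty\lesssim1 .
\]
So the first term is acceptable. Finally,
\[
\delta[A_0,A]=\partial_y[p,A]+\big([q,A]-[p,\partial_yA]+[\tilde A_0,\delta A]\big),
\]
and the expression in parentheses is $O(\eta)$ in $X_1$. It remains to treat
\[
\Gamma\partial_y^2[p,A]=(\lambda^2\Gamma-1)[p,A]-\Gamma\partial_x\big([p,B]-[Lm,A]\big).
\]
The first term is $O(\eta)$ in $X$. In the second, $[p,B]-[Lm,A]$ is $O(\eta)$ in $L^1$ and bounded in $L^{3/2}$.
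\end{proof}

Since $\Theta$ and $\nabla\Theta$ are bounded, $\zeta\in L^\infty_tH^1$. Lemma \ref{diff} then gives $\partial_t\zeta\in L^\infty_tH^{-1}$. The symmetry of $\mathsf h_u$ yields
\[
\Big|\frac d{dt}\|\zeta\|_2^2\Big|\lesssim\|\zeta\|_2^2\log\big(e^4+\|\zeta\|_2^{-1}\big).
\]
Osgood's lemma now gives uniqueness and continuous dependence in $L^2$ for solutions bounded in $H^1$.

\subsection{Existence and conservation of energy}

Put $\mathcal M(u)=\cH(u)-A_0u$ and consider, for $\varepsilon>0$,
\[
\partial_tu=-i\cH(u)-\varepsilon\mathcal M(u).
\]
The linear part is $(i+\varepsilon)\Delta$, and the nonlinearity is Lipschitz from bounded subsets of $H^1$ to $L^2$. There is thus a solution in $C_tH^1\cap L^2_tH^2\cap H^1_tL^2$ for as long as its $H^1$ norm stays bounded. The mass does not increase, since $\ip{u}{\mathcal M(u)}\ge0$. For $u\in H^2$,
\[
dE(u)[\phi]=2\Re\ip{\mathcal M(u)}{\phi}+\int\Tr J_y\big(\sA(\phi,u)+\sA(u,\phi)\big).
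\]
Take $\phi=-i\cH(u)$ and write $D_yA_0=\partial_yA_0+i[A,A_0]$. The first term equals
\[
2\Re\ip{\mathcal M(u)}{-iA_0u}=\int\Tr(J_xLJ_y-J_yD_yA_0).
\]
By the computation leading to \eqref{Fty}, the second term equals $\int\Tr J_y(D_yA_0-LJ_x)$. The two cancel, because $L$ is symmetric for the trace pairing. Hence, by \eqref{bil} and \eqref{coer},
\[
\frac d{dt}E(u)\le-2\varepsilon\|\mathcal M(u)\|_2^2+C\varepsilon\|\mathcal M(u)\|_2\|u\|_Y^2\|D_yu\|_2\le C'\varepsilon E(u)^2 .
\]
So, for any $T$ and small $\varepsilon$, the solutions exist on $[0,T]$ and satisfy $E(u(t))\le E(u_0)+o(1)$. They are bounded in $L^\infty_tH^1\cap W^{1,\infty}_tH^{-1}$. Their mass outside a ball of radius $R$, measured with a smooth cutoff, grows at rate $O(R^{-1})$. A subsequence therefore converges in $C_tL^2$ and, by interpolation, in $C_t(Y\cap L^6)$. By \eqref{bil}, the limit solves \eqref{ax} and satisfies $E(u(t))\le E(u_0)$.

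The same construction works backward in time and from any initial time. Uniqueness then turns the energy inequality into an equality. Mass is conserved because $\mathsf h_u$ is symmetric. By \eqref{coer}, bounded sets of data in $H^1$ give uniformly bounded solutions. This completes the proof of Theorem \ref{uniq}(i). \qed

\end{document}
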